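\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hg}{\hat g}
\newcommand{\hc}{\hat c}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Global scalar curvature rigidity of small balls]{Global scalar curvature rigidity of small balls in Einstein and static manifolds}
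\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a positive mass theorem for backgrounds without parallel or Killing spinors. A small geodesic ball in an arbitrary Ricci-flat manifold is the only compact spin manifold with nonnegative scalar curvature, the same boundary metric and at least the same mean curvature. No closeness of the competitor is assumed. The analogous statement holds for small spherical caps, and with a volume constraint for all Einstein metrics of negative scalar curvature. We determine exactly which Riemannian metrics are rigid in this sense near a point. As an application, we prove positivity of a Brown--York mass with an Einstein or static reference metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

By the positive mass theorem \cite{SY,Wit}, a compactly supported change of the Euclidean metric cannot increase its scalar curvature. The change may be arbitrarily large and may alter the topology. Min-Oo \cite{MO} proved the corresponding statement for hyperbolic space. His conjecture that it also holds for the hemisphere was refuted by Brendle, Marques and Neves \cite{BMN}.

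Dahl and Kr\"oncke \cite{DK} asked which Einstein manifolds have this property, called \emph{scalar curvature rigidity} (SCR). They answered the question for deformations that are \emph{close} to the given metric: under mild assumptions, an open Einstein manifold is rigid against such deformations if and only if it is linearly stable. In particular, small balls are rigid. They compare this with the fact that short geodesics and small pieces of minimal surfaces are minimizing.

A short geodesic, however, minimizes among all curves, and not only among nearby ones. The corresponding question for Einstein metrics is the subject of this paper. Second variation arguments cannot answer it. Witten's method needs a parallel or Killing spinor on the background, and the method of Llarull \cite{Lla,GS,Lott} needs a nonnegative curvature operator together with an inequality between the two metrics. We show that none of these assumptions is necessary on small balls.

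\subsection{Rigidity of small balls}

All manifolds have dimension $n\geq3$.

\begin{defn}
An open Riemannian manifold $(U,\hg)$ is \emph{globally SCR} if it has the following property. Whenever a metric $g$ on $U$ agrees with $\hg$ outside a compact set $K$ and satisfies $\vol(K,g)=\vol(K,\hg)$ and $\scal^g\geq\scal^{\hg}$, we have $\scal^g\equiv\scal^{\hg}$.
\end{defn}

To allow changes of topology, let $B$ be a small closed geodesic ball in $(M,\hg)$. A \emph{spin fill-in} of $\partial B$ is a compact connected Riemannian spin manifold $(N,g)$ together with an isometry $\partial N\to\partial B$. We write $H$ and $\hat H$ for the mean curvatures of $\partial N$ and $\partial B$.

The relevant condition on the background is the \emph{$V$-static equation} of Miao and Tam \cite{MT,CEM},
\begin{equation}\label{eq:Vstatic}
\hat\nabla^2V+(\hat\Delta V)\hg-V\ric^{\hg}=\kappa\,\hg ,
\end{equation}
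where $V$ is a function, $\kappa$ is a constant, and $\hat\Delta$ is the nonnegative Laplacian. A solution with $\kappa=0$ is a \emph{static potential}. If $\ric^{\hg}=\lambda\hg$, then $V=1$ is a solution with $\kappa=-\lambda$.

\begin{thm}\label{thm:main}
Let $(M,\hg)$ be a Riemannian manifold and let $p\in M$. The following statements are equivalent.
\begin{itemize}
\item[(i)] Some neighborhood of $p$ is globally SCR.
\item[(ii)] Near $p$, equation \eqref{eq:Vstatic} has a solution with $V>0$ and $\kappa\geq0$.
\item[(iii)] The function $\scal^{\hg}$ is constant near $p$, and every sufficiently small geodesic ball $B$ about $p$ has the following property. Any spin fill-in $(N,g)$ of $\partial B$ with
\[
\scal^g\geq\scal^{\hg},\qquad H\geq\hat H,\qquad \vol(N,g)\leq\vol(B,\hg)
\]
is isometric to $(B,\hg)$.
\end{itemize}
If (ii) holds with $\kappa=0$, then (i) and (iii) hold without the conditions on the volume.
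\end{thm}

Statement (i) involves no spin assumption, since balls are spin. For Einstein metrics the theorem takes the following form.

\begin{cor}\label{cor:Einstein}
Let $\ric^{\hg}=\lambda\hg$ and $p\in M$.
\begin{itemize}
\item[(a)] If $\lambda=0$, then (i) and (iii) hold without the conditions on the volume.
\item[(b)] If $\lambda<0$, then (i) and (iii) hold.
\item[(c)] If $\lambda>0$, then (i) and (iii) hold if and only if $\hat\nabla^2V=-\frac{\lambda}{n-1}V\hg$ has a positive solution near $p$.
\end{itemize}
\end{cor}

\begin{exmp}
The Riemannian Schwarzschild and Taub-Bolt metrics have no parallel spinors, even locally, and their scalar curvature can be increased on large compact sets \cite{DK}. Many further unstable Ricci-flat metrics appear in \cite{Ozu}. By (a), small balls in all of them are as rigid as Euclidean balls. We know of no earlier result of this kind for a Ricci-flat metric of generic holonomy.
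\end{exmp}

\begin{exmp}
The equation in (c) forces a local warped product structure. Hence no nonempty open subset of $\mathbb{C}P^2$ is globally SCR, although small balls are rigid against nearby metrics by \cite{DK}.
\end{exmp}

On the sphere, a height function is a static potential. We obtain Min-Oo's conjecture for small caps.

\begin{cor}\label{cor:caps}
For each $n\geq3$ there is $r_n>0$ with the following property. Let $B\subset S^n$ be a geodesic ball of radius $r<r_n$. Then every spin fill-in of $\partial B$ with $\scal^g\geq n(n-1)$ and $H\geq(n-1)\cot r$ is isometric to $B$.
\end{cor}

The closest earlier results assume that $g$ is $C^2$-close to $\hg$. Under this assumption, rigidity was proved for spherical caps by Brendle--Marques \cite{BM} and Cox--Miao--Tam \cite{CMT}, and for small balls in static spaces by Qing--Yuan \cite{QY}. Yuan \cite{Yuan} proved the corresponding volume comparison for small balls in $V$-static spaces. Without closeness, rigidity was known for Euclidean and hyperbolic domains, see \cite{Miao,ST,MO}. For spherical domains it was known under additional hypotheses, such as a lower Ricci bound \cite{HW} or, for the three-dimensional hemisphere, an isoperimetric condition \cite{Eic}. A volume comparison for three-manifolds with boundary appears in \cite{Vol}.

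\subsection{Quasi-local mass}

Shi and Tam \cite{ST} proved that a convex Euclidean domain has the largest total mean curvature among all mean convex spin fill-ins with nonnegative scalar curvature. For $n\geq4$, a generic metric on $S^{n-1}$ does not bound a Euclidean domain. Our second result allows an arbitrary Ricci-flat reference metric, and more generally any metric satisfying (ii).

\begin{thm}\label{thm:BY}
Assume that (ii) of Theorem \ref{thm:main} holds, and let $\Lambda\geq1$. Then every sufficiently small geodesic ball $B$ about $p$ has the following property. If $(N,g)$ is a spin fill-in of $\partial B$ with $\scal^g\geq\scal^{\hg}$ and $0<H\leq\Lambda\hat H$, then
\[
\int_{\partial B}V(\hat H-H)+\kappa\bigl(\vol(N,g)-\vol(B,\hg)\bigr)\geq0 .
\]
Equality implies that $(N,g)$ is isometric to $(B,\hg)$.
\end{thm}

\begin{rem}
The admissible radii are not explicit. We do not know whether the spin assumption, or the upper bound on $H$ in Theorem \ref{thm:BY}, can be removed. Our results also leave open whether closed Ricci-flat manifolds of generic holonomy exist.
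\end{rem}

Both theorems follow from one inequality, proved in Section \ref{sec:comparison}. We map the competitor to the background by harmonic functions $F^a$. As in \cite{Lla,GS}, we twist the Dirac operator with the pulled-back spinor bundle. For a twisted spinor $\psi$, let $Z^a$ be the difference between Clifford multiplication of $\psi$ by $dF^a$ on the competitor and by $dx^a$ on the background. Then three facts come together.
\begin{itemize}
\item Up to terms involving the Ricci tensor, the curvature term in the Lichnerowicz formula is exactly quadratic in $Z$.
\item The defect $Z$ satisfies a Dirac equation of its own. This gives $\|Z\|_{L^2}\leq C\|\nabla\psi\|_{L^2}$, where $C$ does not depend on the competitor.
\item The map $F$ is one-to-one up to an error of order $\|\nabla\psi\|_{L^2}^2$. This allows us to cancel the remaining linear terms by means of \eqref{eq:Vstatic}.
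\end{itemize}
The Dirac equation for $Z$ is a nonlinear relative of the stability argument of Dai, Wang and Wei \cite{DWW}. The third fact rests on Allard's strong constancy lemma \cite{All}, see Section \ref{sec:constancy}. Coordinates that solve elliptic equations, and decompositions into good and bad sets, are familiar from stability results for the positive mass theorem and for Llarull's theorem \cite{BKKS,DS,HZ,WZ}. Here we need all errors to be of the same order as the energy of $\psi$, so that they can be absorbed.

\section{Notation, conventions, and formulas}\label{sec:formulas}

We use the conventions of \cite{DK}. Thus $R_{ijkl}=g(R(\partial_i,\partial_j)\partial_k,\partial_l)$ and $\Delta=\nabla^*\nabla$. The boundary of the Euclidean unit ball has mean curvature $n-1$, and $B_r$ denotes the open Euclidean ball of radius $r$ about the origin. Repeated indices are summed. Riemannian measures are omitted from integrals.

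Let $T$ denote the left hand side of \eqref{eq:Vstatic}. It is the adjoint of the linearized scalar curvature $D_{\hg}\scal$, applied to $V$. We have
\begin{equation}\label{eq:divT}
\tr T=(n-1)\hat\Delta V-V\scal^{\hg},\qquad \hat\nabla^aT_{ab}=-\tfrac12V\,\partial_b\scal^{\hg}.
\end{equation}
In particular, $\scal^{\hg}$ is locally constant wherever \eqref{eq:Vstatic} holds with $V>0$.

Let $(X,g)$ be a spin $n$-manifold, let $\hg$ be a metric on $\R^n$, and let $F=(F^1,\dots,F^n)\colon X\to\R^n$ be a map. In formulas on $X$, objects defined on $\R^n$ are evaluated at $F$ unless we indicate otherwise. Let $S$ and $\hat S$ be the complex spinor bundles of $g$ and $\hg$. We equip $\operatorname{Hom}(F^*\hat S,S)$ with the induced connection $\nabla$ and with the real part $\langle\cdot,\cdot\rangle$ of the Hilbert--Schmidt product, scaled so that unitary maps have length one.

This bundle carries two commuting skew-adjoint Clifford actions: the action $c$ of $T^*X$ by composition on the left, and the action $\hc$ of $F^*T^*\R^n$ by composition on the right. We write
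\[
c^a=c(dF^a),\qquad \hc^a=\hc(dx^a),\qquad D=c(e_i)\nabla_{e_i},
\]
where $(e_i)$ is an orthonormal frame. The Lichnerowicz formula reads
\begin{equation}\label{eq:Lich}
D^2=\nabla^*\nabla+\tfrac14\scal^g+\cR,\qquad \cR=\tfrac18\hat R_{abcd}\,c^ac^b\hc^c\hc^d .
\end{equation}
For a section $\psi$ we define
\[
Z^a=(c^a-\hc^a)\psi,\qquad P^{ab}=g(dF^a,dF^b)-\hg^{ab}.
\]
The tensor $P$ vanishes exactly where $dF$ is an isometry. Traces of $P$ are taken with respect to $\hg$.

\begin{lem}\label{lem:formulas}
Every section $\psi$ satisfies
\begin{align}
P^{ab}|\psi|^2&=\langle Z^a,\hc^b\psi\rangle+\langle Z^b,\hc^a\psi\rangle+\langle Z^a,Z^b\rangle,\label{eq:P}\\
4\langle\cR\psi,\psi\rangle&=-\bigl(\scal^{\hg}+\ric^{\hg}_{ab}P^{ab}\bigr)|\psi|^2+O\bigl(|\hat R|\,|Z|^2\bigr),\label{eq:curv}\\
DZ^a&=-2\nabla_{\nabla F^a}\psi-(c^a+\hc^a)D\psi+\hat\Gamma^a_{bc}\hc^cZ^b+(\Delta^gF^a-\hat\Delta x^a)\psi .\label{eq:DZ}
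\end{align}
Moreover, if $Y$ is a vector field on $\R^n$, then the one-form $j_Y(v)=\langle c(v)\psi,\hc(Y)\psi\rangle$ satisfies
\begin{equation}\label{eq:div}
\dive j_Y=2\langle D\psi,\hc(Y)\psi\rangle+(\hat\nabla_aY^a)|\psi|^2+\hat\nabla_aY_b\,\langle Z^a,\hc^b\psi\rangle .
\end{equation}
\end{lem}

\begin{proof}
We have $\langle c^a\psi,c^b\psi\rangle=g(dF^a,dF^b)|\psi|^2$ and $\langle\hc^a\psi,\hc^b\psi\rangle=\hg^{ab}|\psi|^2$. Inserting $c^a\psi=\hc^a\psi+Z^a$ gives \eqref{eq:P}.

Next, $8\langle\cR\psi,\psi\rangle=-\hat R_{abcd}\langle\hc^c\hc^dc^b\psi,c^a\psi\rangle$. The bilinear form $(\alpha,\beta)\mapsto\hat R_{abcd}\langle\hc^c\hc^d\alpha^b,\beta^a\rangle$ is symmetric, and the first Bianchi identity gives $\hat R_{abcd}\hc^c\hc^d\hc^b=2\ric^{\hg}_{ab}\hc^b$. The same substitution therefore yields
\[
8\langle\cR\psi,\psi\rangle=-2\scal^{\hg}|\psi|^2-4\ric^{\hg}_{ab}\langle Z^a,\hc^b\psi\rangle-\hat R_{abcd}\langle\hc^c\hc^dZ^b,Z^a\rangle .
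\]
Together with \eqref{eq:P}, this proves \eqref{eq:curv}.

Since $\hat\nabla_bdx^a=-\hat\Gamma^a_{bc}dx^c$ and $\hat\Delta x^a=\hg^{bc}\hat\Gamma^a_{bc}$, the Leibniz rule gives
\begin{align*}
D(c^a\psi)&=(\Delta^gF^a)\psi-c^aD\psi-2\nabla_{\nabla F^a}\psi,\\
D(\hc^a\psi)&=\hc^aD\psi-\hat\Gamma^a_{bc}\hc^cc^b\psi=\hc^aD\psi-\hat\Gamma^a_{bc}\hc^cZ^b+(\hat\Delta x^a)\psi .
\end{align*}
The difference is \eqref{eq:DZ}. Finally, $\dive j_Y=2\langle D\psi,\hc(Y)\psi\rangle+\hat\nabla_aY_b\langle c^a\psi,\hc^b\psi\rangle$, which is \eqref{eq:div}.
\end{proof}

\section{A constancy lemma}\label{sec:constancy}

The following lemma will be applied to the multiplicity function of the map $F$. Its conclusion is linear in the measure $\nu$. All notions in this section are Euclidean.

\begin{lem}\label{lem:constancy}
Given $R,A\geq1$, there are $\gamma,C>0$, depending only on $n,R,A$, with the following property. Let $\cN\colon B_{5R}\to\{0,1,2,\dots\}$ satisfy $\int\cN\leq A$, and let $\nu$ be a finite measure on $B_{5R}$. Suppose that
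\begin{equation}\label{eq:almostconst}
\Bigl|\int\cN\dive Y\,dy\Bigr|\leq\int\bigl(|Y|+|\partial Y|\bigr)\bigl(\gamma\cN\,dy+d\nu\bigr)
\end{equation}
for all $Y\in C_c^\infty(B_{5R},\R^n)$. Then
\begin{equation}\label{eq:constancy}
\int_{B_R}|\cN-1|\leq C\Bigl(\nu(B_{5R})+\int_{B_{2R}\setminus B_R}|\cN-1|\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Put $\beta=4^{-n-1}$ and $A'=\max\{2,A/|B_{4R}|\}$. We claim that the following holds if $\gamma$ is small.
\begin{itemize}
\item[$(*)$] Let $B_{2r}(y)\subset B_{5R}$. If the mean of $\cN$ over this ball is at most $A'$ and $\nu(B_{2r}(y))\leq\gamma r^n$, then there is an integer $k$ such that the mean of $|\cN-k|$ over $B_r(y)$ is at most $\beta$.
\end{itemize}
This is a consequence of Allard's strong constancy lemma \cite{All}. We recall the argument, following \cite{DDG}.

If $(*)$ fails for a sequence $\gamma_j\to0$, rescaling gives integer-valued functions $\cN_j\geq0$, bounded in $L^1(B_2)$, whose gradients tend to zero in the dual of $C^1_c(B_2)$. By the Hahn--Banach theorem, $\nabla\cN_j=\dive E_j+f_j$ with measures $E_j,f_j$ whose masses tend to zero. After a mollification on a slightly smaller ball, which changes $\cN_j$ by $o(1)$ in $L^1$, all these objects are smooth. A subsequence of $\cN_j$ converges weakly to a constant $k$. For a cut-off function $\zeta\geq0$ we have
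\[
\nabla(\zeta\cN_j)=\dive(\zeta E_j)+\bigl(\cN_j\nabla\zeta+\zeta f_j-E_j\nabla\zeta\bigr).
\]
We recover $\zeta\cN_j$ by convolving with the gradient of the Newtonian kernel. The contribution of the first term tends to zero in measure, by the weak $(1,1)$ estimate for singular integrals. The bracket is bounded in $L^1$ and converges weakly to $k\nabla\zeta$, so its contribution converges to $k\zeta$ in $L^1_{\mathrm{loc}}$. Thus the nonnegative functions $\zeta\cN_j$ converge to $k\zeta$ in measure. Their integrals converge as well, so they converge in $L^1$. It follows that $k$ is an integer, and we have a contradiction. This proves $(*)$.

We may assume that the bracket in \eqref{eq:constancy} is as small as we like, because the left hand side is at most $A+|B_R|$. Then $(*)$ applies with $y=0$ and $r=2R$, and the information on the annulus forces $k=1$.

Fix $y\in B_R$, put $r_j=2^{-j}R$, and let $m_j$ be the mean of $|\cN-1|$ over $B_{r_j}(y)$. We have just seen that $m_0\leq2^n\beta$. Suppose that $m_j\leq2^n\beta$ and $\nu(B_{r_j}(y))\leq\gamma r_{j+1}^n$. Then $m_{j+1}\leq1/4$, so the integer provided by $(*)$ is again $1$, and hence $m_{j+1}\leq\beta$.

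If $y$ is a Lebesgue point with $\cN(y)\neq1$, this induction must stop. At the first index $j$ with $\nu(B_{r_j}(y))>\gamma r_{j+1}^n$ we still have $m_j\leq2^n\beta$, and therefore
\[
\int_{B_{r_j}(y)}|\cN-1|\leq C\,\nu(B_{r_j}(y)).
\]
The Besicovitch covering theorem now gives \eqref{eq:constancy}.
\end{proof}

\section{The comparison inequality}\label{sec:comparison}

Let $R\geq200$ and $\epsilon>0$. We consider a smooth metric $\hg$ and a smooth function $V$ on $\R^n$ which satisfy the following assumptions.
\begin{itemize}
\item[(A)] We have $\|\hg-g_{\mathrm{eucl}}\|_{C^4}+\|V-1\|_{C^4}\leq\epsilon$. Outside $B_{4R}$ we have $\hg=g_{\mathrm{eucl}}$ and $V=1$.
\item[(B)] On $B_{2R}$, the coordinates $x^a$ are $\hg$-harmonic and \eqref{eq:Vstatic} holds with $\kappa\geq0$.
\end{itemize}
Then $\scal^{\hg}$ equals a constant $\hat s$ on $B_{2R}$, and $|\hat s|+\kappa\leq C\epsilon$. Let $\Omega$ be the closed $\hg$-geodesic ball of radius $1/2$ about the origin, and let $\Sigma=\partial\Omega$.

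With Section \ref{sec:BY} in mind, we allow a fill-in to consist of two smooth pieces, glued along a closed hypersurface on which the induced metrics and the mean curvatures agree.

\begin{thm}\label{thm:comparison}
There are constants $R,\epsilon,C$, depending only on $n$, with the following property. Assume (A) and (B). Let $(N,g)$ be a spin fill-in of $\Sigma$ with $\scal^g\geq\hat s$, and let $h$ be a continuous function on $\Sigma$ with
\[
h\leq H-\hat H,\qquad |h|\leq\epsilon .
\]
Then there is a number $\cE\geq0$ such that
\begin{equation}\label{eq:comparison}
\cE+\int_\Sigma Vh\leq\kappa\bigl(\vol(N,g)-\vol(\Omega,\hg)\bigr)+C\int_\Sigma h^2 ,
\end{equation}
and $\cE=0$ only if $(N,g)$ is isometric to $(\Omega,\hg)$.
\end{thm}

\begin{proof}
The proof has six steps. The radius $R$ is fixed in Step 1, a threshold $\eta$ is fixed in Step 4, and $\epsilon$ is chosen last. All constants $C$, and those implicit in $O(\cdot)$, depend only on $n$. In particular, they do not depend on $(N,g)$.

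Glue $N$ to $X_e=(\R^n\setminus\Omega,\hg)$ using Fermi coordinates along $\Sigma$. The result is a connected spin manifold $X$ with a piecewise smooth Lipschitz metric, which we again call $g$. We keep the coordinates $x$ on $X_e$ and put
\[
X_r=N\cup\{x\in X_e:|x|\leq r\},\qquad K=X_{6R},\qquad K_e=K\cap X_e .
\]
The functions and spinors constructed below are locally of class $W^{2,q}$ and $W^{1,q}$, respectively, for all $q<\infty$. Hence Lemma \ref{lem:formulas} holds almost everywhere. The integrated form of \eqref{eq:Lich} holds for $H^1$ sections if $\scal^g$ is supplemented by the measure $2(H-\hat H)\delta_\Sigma$, as in \cite{ST}. Indeed, the boundary terms from the two sides of a corner cancel except for the mean curvatures.

\medskip\noindent
\textbf{Step 1: Harmonic coordinates on the competitor.}
The functions $\sigma^a=\hat\Delta x^a$ are supported in $2R\leq|x|\leq4R$. Regard them as functions on $X_e\subset X$, and solve
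\[
\Delta^gF^a=\sigma^a\ \text{ on }X,\qquad \xi:=F-x\to0\ \text{ at infinity}.
\]
Thus $F$ is harmonic on $X_{2R}$, and $\xi$ is harmonic on $X_e$.

Let $m=\max_{X_1}|F|$. For small $\epsilon$, the function $|x|^{-1/2}$ is superharmonic on $|x|\geq1$. Hence $|\xi|\leq(m+1)|x|^{-1/2}$ there. The maximum principle on $X_4$ gives $m\leq4+\frac12(m+1)$, so $m\leq9$. Using interior estimates, we obtain
\[
|F|\leq9\ \text{ on }X_1,\qquad |\xi|\leq10|x|^{-1/2}\ \text{ for }|x|\geq1,\qquad |d\xi|\leq C|x|^{-3/2}\ \text{ for }|x|\geq2 .
\]
The last constant is independent of $R$ as long as $R\epsilon\leq1$. We fix $R$ so large that $|\xi|\leq1$ and $|d\xi|\leq1/10$ for $|x|\geq R/2$.

By the contraction principle, every $y$ with $|y|\geq R-20$ has exactly one preimage under $F$. Cut off $\xi$ between the radii $R/2$ and $R-40$. This gives a diffeomorphism $\bar F$ of $\R^n$ which equals $F$ for $|x|\geq R-40$. The set $\Omega'=\bar F(\overline{B_R})$ satisfies
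\begin{equation}\label{eq:Omegaprime}
F^{-1}(\Omega')=X_R,\qquad \Omega'\subset B_{2R}.
\end{equation}
Outside $X_{5R}$, both $g$ and the twisting bundle $F^*\hat S$ are flat, and $V\circ F=1$.

Let $\dot H^1$ denote the completion of the compactly supported Lipschitz functions, or sections, in the norm $\|\nabla\cdot\|_{L^2}$. For functions $\phi\in\dot H^1$ we claim the Hardy inequality
\begin{equation}\label{eq:Hardy}
\int_K|dF|^2\phi^2+\int_{X_e}|x|^{-2}\phi^2+\int_\Sigma\phi^2\leq C\int_X|d\phi|^2 .
\end{equation}
The second and third terms are bounded by $C\int_{X_e}|d\phi|^2$, by the Euclidean Hardy and trace inequalities. If $\phi$ is supported in $X_{2R}$, then harmonicity gives
\[
\int|dF|^2\phi^2=-2\int\phi\,F^a\,g(dF^a,d\phi)\leq C\bigl\||dF|\phi\bigr\|_{L^2}\|d\phi\|_{L^2}.
\]
The general case follows by a cut-off, since $|dF|\leq C$ for $|x|\geq R$. By Kato's inequality, \eqref{eq:Hardy} also holds for sections.

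\medskip\noindent
\textbf{Step 2: The spinor.}
The scalar curvature may be negative on a part of $N$ where $dF$ is small, and there \eqref{eq:Hardy} is of no use. We therefore add a mass term. Choose a function $\mu\geq0$, supported in $X_2$, with $\mu^2=|\hat s|/4$ on $X_1$ and $\mu+|d\mu|\leq C\sqrt\epsilon$. For $\chi\in\dot H^1$ we have
\[
\|(D\pm i\mu)\chi\|_{L^2}^2\geq\|D\chi\|_{L^2}^2+\int\bigl(\mu^2-|d\mu|\bigr)|\chi|^2 .
\]
Now use \eqref{eq:Lich}. We have $\frac14\scal^g+\mu^2\geq0$ on $N$, and $H-\hat H\geq-\epsilon$. The terms $d\mu$ and $\scal^g|_{X_e}$ are small and live on $K_e$, while $|\cR|\leq C\epsilon|dF|^2\,1_K$. Hence \eqref{eq:Hardy} gives, for small $\epsilon$,
\begin{equation}\label{eq:coercive}
\|\nabla\chi\|_{L^2}\leq2\|(D\pm i\mu)\chi\|_{L^2}.
\end{equation}
An $L^2$ solution of $(D\mp i\mu)\chi=0$ lies in $H^1$, and so it vanishes. Consequently the operators $D\pm i\mu\colon\dot H^1\to L^2$ are isomorphisms.

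Define $Q=-\frac1n\hg_{ab}\hc^ac^b$. Then $|Q|\leq C|dF|$ and $(Q-1)\psi=-\frac1n\hg_{ab}\hc^aZ^b$. By \eqref{eq:Hardy}, the operator $\mu Q\colon\dot H^1\to L^2$ has norm at most $C\sqrt\epsilon$. Thus $D+i\mu-i\mu Q$ is an isomorphism as well.

Trivialize $\hat S$ by the orthonormal frame obtained from $(\partial_a)$ by the Gram--Schmidt process. This trivializes both $S$ and $F^*\hat S$ over $X_e$. Let $\psi_0$ be the section over $X_e$ given by the identity matrix. It is parallel outside $X_{5R}$. Correcting a cut-off of $\psi_0$ by an element of $\dot H^1$, we find a solution of
\begin{equation}\label{eq:psi}
D\psi=i\mu(Q-1)\psi,\qquad \psi\to\psi_0\ \text{ at infinity}.
\end{equation}
We define
\[
\cE=\int_X|\nabla\psi|^2 .
\]
Equation \eqref{eq:psi} and inequality \eqref{eq:Hardy} imply
\begin{equation}\label{eq:basic}
|D\psi|\leq C\sqrt\epsilon\,|Z|\,1_K,\qquad
\int_K|dF|^2(|\psi|-1)^2+\int_{K_e}(|\psi|-1)^2+\int_\Sigma(|\psi|-1)^2\leq C\cE .
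\end{equation}
Decaying solutions of the Euclidean Dirac equation are $O(|x|^{1-n})$. Hence $\psi-\psi_0$ and $Z$ are $O(|x|^{1-n})$, with the corresponding decay of derivatives. No boundary terms at infinity will therefore occur below.

\medskip\noindent
\textbf{Step 3: Estimating the defect.}
We prove that
\begin{equation}\label{eq:Zestimate}
\|Z\|_{L^2(K)}^2+\|\xi\|_{H^1(K_e)}^2\leq C\cE .
\end{equation}
By \eqref{eq:DZ},
\begin{equation}\label{eq:DZ2}
(D+i\mu)Z^a=-2\nabla_{\nabla F^a}\psi+E^a+(\sigma^a-\sigma^a\circ F)\psi ,
\end{equation}
where $E^a=i\mu Z^a-(c^a+\hc^a)D\psi+\hat\Gamma^a_{bc}\hc^cZ^b$. We claim that
\begin{equation}\label{eq:E}
|E|\leq C\sqrt\epsilon\,|dF|\,|Z|\,1_K .
\end{equation}
Where $|dF|\geq1/2$, this follows from \eqref{eq:basic}. A point with $|dF|<1/2$ lies in $X_R$, so $\sigma\circ F=0$ there. Using \eqref{eq:psi}, we can then write
\[
E^a=2i\mu\,c^a\psi-i\mu(c^a+\hc^a)Q\psi+\hat\Gamma^a_{bc}\hc^cc^b\psi .
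\]
Each term is $O(\sqrt\epsilon\,|dF||\psi|)$. At such a point we also have $|\psi|\leq4|Z|$, and \eqref{eq:E} follows.

The last term in \eqref{eq:DZ2} is supported in $R\leq|x|\leq5R$, where it is bounded by $C\epsilon(|\xi|+||\psi|-1|)$.

Let $\chi^a\in\dot H^1$ solve $(D-i\mu)\chi^a=1_KZ^a$. Outside $K$, it is a decaying solution of the Euclidean Dirac equation. Its $L^2$ norm there is thus controlled by its $L^2$ norm on $6R\leq|x|\leq8R$. Together with \eqref{eq:Hardy} and \eqref{eq:coercive}, this gives
\[
\bigl\||dF|\chi\bigr\|_{L^2(X)}+\|\chi\|_{L^2(X_e)}\leq C\|Z\|_{L^2(K)} .
\]
Now $\|Z\|_{L^2(K)}^2=\int\langle\chi^a,(D+i\mu)Z^a\rangle$. Inserting \eqref{eq:DZ2} and \eqref{eq:E}, we obtain
\begin{equation}\label{eq:Z1}
\|Z\|_{L^2(K)}\leq C\bigl(\sqrt\cE+\sqrt\epsilon\,\|Z\|_{L^2(K)}+\epsilon\|\xi\|_{L^2(K_e)}\bigr).
\end{equation}

It remains to estimate $\xi$. If $\omega$ is the connection form of $\hat S$, then $\nabla\psi_0=\omega-F^*\omega$ on $X_e$. Hence $|\nabla\psi_0|\leq C\epsilon(|\xi|+|d\xi|)1_{K_e}$. The Hardy inequality on $X_e$ gives
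\[
\|\psi-\psi_0\|_{L^2(K_e)}\leq C\bigl(\sqrt\cE+\epsilon\|\xi\|_{H^1(K_e)}\bigr).
\]
On $X_e$ we have $Z^a=c(d\xi^a)\psi+(c(dx^a)-\hc^a)\psi$ and $|(c(dx^a)-\hc^a)\psi_0|\leq C\epsilon|\xi|$. Therefore
\[
|d\xi|\leq|d\xi||\psi|+|d\xi|\,\bigl||\psi|-1\bigr|
\leq C\Bigl(|Z|+|\psi-\psi_0|+\epsilon|\xi|+(1+|dF|)\bigl||\psi|-1\bigr|\Bigr).
\]
For $r\geq4R$, the mean of $\xi$ over $|x|=r$ equals $\alpha r^{2-n}$ with a constant vector $\alpha$. Thus $|\alpha|\leq C\|d\xi\|_{L^2(K_e)}$, and the Poincar\'e inequality gives $\|\xi\|_{L^2(K_e)}\leq C\|d\xi\|_{L^2(K_e)}$. Using \eqref{eq:basic}, we conclude that
\[
\|\xi\|_{H^1(K_e)}\leq C\bigl(\|Z\|_{L^2(K)}+\sqrt\cE+\epsilon\|\xi\|_{H^1(K_e)}\bigr).
\]
For small $\epsilon$, this and \eqref{eq:Z1} prove \eqref{eq:Zestimate}. Since $\xi$ is harmonic, we also get
\begin{equation}\label{eq:xiC1}
|\xi|^2+|d\xi|^2\leq C\cE\qquad\text{on }R/2\leq|x|\leq5R .
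\end{equation}

\medskip\noindent
\textbf{Step 4: The multiplicity of $F$.}
For a small $\eta>0$, define the good set
\[
G=\bigl\{x\in K:\ |Z|\leq\eta,\ \bigl||\psi|-1\bigr|\leq\eta\bigr\}.
\]
Let $J$ be the absolute value of the Jacobian of $F\colon(X,g)\to(\R^n,\hg)$. By \eqref{eq:P},
\begin{equation}\label{eq:J}
|P|\leq C|Z|,\qquad J=1+\tfrac12\tr P+O(|P|^2)\qquad\text{on }G .
\end{equation}
In particular, $|dF|$ is comparable to $1$ on $G$.

Everywhere we have $|dF||\psi|\leq C(|\psi|+|Z|)$ and $|\psi|\leq C(|dF||\psi|+|Z|)$. Consider $|dF|^2+|\psi|^2+|dF|^2|\psi|^2$ at a point of $K\setminus G$. If $||\psi|-1|>\eta$, it is at most $C\eta^{-2}(|dF|^2(|\psi|-1)^2+|Z|^2)$. Otherwise $|Z|>\eta$, and it is at most $C\eta^{-2}|Z|^2$. Hence \eqref{eq:basic} and \eqref{eq:Zestimate} give
\begin{equation}\label{eq:errors}
\int_G\bigl(|P|^2+(|\psi|-1)^2\bigr)+\int_{K\setminus G}\bigl(|dF|^2+|\psi|^2+|dF|^2|\psi|^2\bigr)\leq C\eta^{-2}\cE .
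\end{equation}

Let $\cN(y)$ be the number of points in $F^{-1}(y)\cap G$. By the area formula, and by \eqref{eq:Hardy} with $\phi=1$ on $K$, we have $\int\cN\leq C\int_K|dF|^2\leq A$. Here $A$ does not depend on $\eta$.

Integrate \eqref{eq:div} for $Y\in C_c^\infty(B_{5R},\R^n)$, and assume $\epsilon\leq\eta$. On $G$, the integrand differs from $\partial_aY^a$ times the absolute Euclidean Jacobian of $F$ by at most $C\eta(|Y|+|\partial Y|)$. On $K\setminus G$, it is bounded by $C(|Y|+|\partial Y|)(|\psi|^2+|Z|^2)$. Thus \eqref{eq:almostconst} holds with $C\eta$ in place of $\gamma$, where $\nu$ is the image under $F$ of the measure $C(|\psi|^2+|Z|^2)1_{K\setminus G}$. We now fix $\eta$ so that Lemma \ref{lem:constancy} applies.

The mass of $\nu$ is at most $C\cE$. Points of $B_{5R}\setminus B_R$ have a single preimage, at which $dF$ is close to the identity. So \eqref{eq:errors} gives $\int_{B_{5R}\setminus B_R}|\cN-1|\leq C\cE$. By the lemma, $\int_{B_{5R}}|\cN-1|\leq C\cE$. For every bounded function $\phi$ vanishing outside $B_{5R}$, we conclude that
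\begin{equation}\label{eq:changeofvar}
\int_G(\phi\circ F)\,J=\int_{(\R^n,\hg)}\phi+O\bigl(\cE\sup|\phi|\bigr).
\end{equation}

\medskip\noindent
\textbf{Step 5: The weighted Lichnerowicz formula.}
We write $\approx$ for equality up to $O(\epsilon\cE)$. Let $W=V\circ F$. Pairing \eqref{eq:Lich} with $W\psi$ and integrating by parts, we get
\begin{multline}\label{eq:weighted}
\int_XW\Bigl(|\nabla\psi|^2-|D\psi|^2+\tfrac14\scal^g|\psi|^2+\langle\cR\psi,\psi\rangle\Bigr)+\frac12\int_\Sigma W(H-\hat H)|\psi|^2\\
=-\frac12\int_X(\Delta^gW)\bigl(|\psi|^2-1\bigr)+\int_X\langle D\psi,c(dW)\psi\rangle .
\end{multline}
We treat the terms using \eqref{eq:basic}, \eqref{eq:Zestimate} and \eqref{eq:errors}. First, $\int W|D\psi|^2\approx0$. By \eqref{eq:curv},
\[
4\int_XW\langle\cR\psi,\psi\rangle\approx-\int_XW(\scal^{\hg}\circ F)|\psi|^2-\int_GV\ric^{\hg}_{ab}P^{ab}.
\]

The chain rule gives
\[
\Delta^gW=(\hat\Delta V)\circ F-\partial_a\partial_bV\,P^{ab}+\partial_aV\,(\sigma^a-\sigma^a\circ F).
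\]
It also gives $|\Delta^gW|\leq C\epsilon|dF|^2$, because $F$ is harmonic wherever $dF$ is small. Using the first formula on $G$ and the second on $K\setminus G$, we find
\[
\int_X(\Delta^gW)\bigl(|\psi|^2-1\bigr)\approx\int_G\hat\Delta V\,\bigl(|\psi|^2-1\bigr).
\]
Next, $c(dW)\psi=\hc(dV)\psi+\partial_aV\,Z^a$. We integrate \eqref{eq:div} with $Y=\hat\nabla V$ and use \eqref{eq:P}. The result is
\[
\int_X\langle D\psi,c(dW)\psi\rangle\approx\frac12\int_G\hat\Delta V\,|\psi|^2-\frac14\int_G\hat\nabla^2_{ab}V\,P^{ab}.
\]
Finally, $\hat\Delta V$ has integral zero on $(\R^n,\hg)$. So \eqref{eq:changeofvar} and \eqref{eq:J} give
\[
\int_G\hat\Delta V\approx-\frac12\int_G\hat\Delta V\,\tr P .
\]
Therefore the right hand side of \eqref{eq:weighted} is $\approx-\frac14\int_G(\hat\nabla^2V+\hat\Delta V\,\hg)_{ab}P^{ab}$. With $T$ as in Section \ref{sec:formulas}, we have shown that
\begin{multline}\label{eq:master}
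4\int_XW|\nabla\psi|^2+2\int_\Sigma W(H-\hat H)|\psi|^2\\
+\int_XW\bigl(\scal^g-\scal^{\hg}\circ F\bigr)|\psi|^2+\int_GT_{ab}P^{ab}\approx0 .
\end{multline}

\medskip\noindent
\textbf{Step 6: Cancelling the linear terms.}
Split the second line of \eqref{eq:master} into its part $I_{\mathrm{in}}$ over $X_R$ and its part $I_{\mathrm{out}}$ over $|x|>R$.

On $X_R$, the map $F$ takes values in $B_{2R}$. Hence $\scal^g\geq\scal^{\hg}\circ F$ and $T=\kappa\hg$ there. By \eqref{eq:J}, \eqref{eq:Omegaprime} and \eqref{eq:changeofvar},
\[
\kappa\int_{G\cap X_R}\tr P\approx2\kappa\int_{G\cap X_R}(J-1)\approx2\kappa\bigl(\vol(\Omega',\hg)-\vol(G\cap X_R,g)\bigr).
\]
Since $\kappa\geq0$, it follows that
\[
I_{\mathrm{in}}\geq2\kappa\bigl(\vol(\Omega',\hg)-\vol(X_R,g)\bigr)-C\epsilon\cE .
\]

The integrands of $I_{\mathrm{out}}$ are supported in $|x|\leq5R$, where \eqref{eq:xiC1} applies. There $g=\hg$, and Taylor expansion about $x$ gives
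\[
P^{ab}=\hat\nabla^a\xi^b+\hat\nabla^b\xi^a+O(\cE),\qquad
\scal^g-\scal^{\hg}\circ F=-d\scal^{\hg}(\xi)+O(\epsilon\cE).
\]
By \eqref{eq:basic} and \eqref{eq:errors}, we may replace $|\psi|^2$ by $1$, drop the restriction to $G$, and evaluate $V$ and $T$ at $x$ rather than at $F(x)$. Then \eqref{eq:divT} shows that the integrand is a divergence:
\[
I_{\mathrm{out}}\approx\int_{|x|>R}2\hat\nabla^a(T_{ab}\xi^b)=-2\kappa\int_{\partial B_R}\hg(\xi,\mathbf n)\approx-2\kappa\bigl(\vol(\Omega',\hg)-\vol(B_R,\hg)\bigr).
\]
Here $\mathbf n$ is the outer unit normal of $B_R$. Adding the two parts, we get
\[
I_{\mathrm{in}}+I_{\mathrm{out}}\geq2\kappa\bigl(\vol(\Omega,\hg)-\vol(N,g)\bigr)-C\epsilon\cE .
\]

On $\Sigma$ we have $|W-V(x)|\leq C\epsilon|\xi|$. By \eqref{eq:basic}, \eqref{eq:Zestimate} and the trace inequality,
\[
\int_\Sigma W(H-\hat H)|\psi|^2\geq\int_\Sigma hW|\psi|^2\geq\int_\Sigma V(x)h-C\|h\|_{L^2(\Sigma)}\sqrt\cE-C\epsilon\cE .
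\]
We insert the last two inequalities into \eqref{eq:master} and divide by two. This gives
\[
(2-C\epsilon)\cE+\int_\Sigma V(x)h\leq\kappa\bigl(\vol(N,g)-\vol(\Omega,\hg)\bigr)+C\|h\|_{L^2(\Sigma)}\sqrt\cE .
\]
For small $\epsilon$, Young's inequality yields \eqref{eq:comparison}.

Suppose that $\cE=0$. Then $|\psi|=1$, and \eqref{eq:Zestimate} gives $Z=0$ on $K$ and $\xi=0$ on $X_e$. By \eqref{eq:P}, the map $F\colon X\to\R^n$ is a local isometry. It is proper and $X$ is connected, so it is a global isometry. It is the identity on $X_e$, and hence maps $N$ onto $\Omega$.
\end{proof}

\begin{rem}\label{rem:scaling}
Suppose that (ii) of Theorem \ref{thm:main} holds, and normalize $V(p)=1$. Choose harmonic coordinates centered at $p$ with $\hg_{ab}(p)=\delta_{ab}$. Multiply lengths and coordinates by $(2r)^{-1}$, which replaces $\kappa$ by $4r^2\kappa$. As $r\to0$, the rescaled pair $(\hg,V)$ converges smoothly on $B_{5R}$ to $(g_{\mathrm{eucl}},1)$. After a cut-off between $B_{2R}$ and $B_{4R}$, assumptions (A) and (B) hold for all small $r$, and $\Omega$ is the rescaled geodesic ball of radius $r$.
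\end{rem}

\section{Global scalar curvature rigidity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{(ii)$\Rightarrow$(iii):} The scalar curvature is constant near $p$ by \eqref{eq:divT}. By Remark \ref{rem:scaling}, we can apply Theorem \ref{thm:comparison} with $h=0$. This gives $\cE\leq\kappa(\vol(N,g)-\vol(B,\hg))$ after rescaling. If $\vol(N,g)\leq\vol(B,\hg)$, or if $\kappa=0$, then $\cE=0$ and $N$ is isometric to $B$.

\smallskip\noindent
\textbf{(iii)$\Rightarrow$(i):} Let $U$ be the interior of a ball $B$ as in (iii). A competitor $g$ on $U$ makes $(B,g)$ a spin fill-in with $H=\hat H$. It is therefore isometric to $(B,\hg)$, and so it has the same constant scalar curvature. The argument is the same without the volume conditions.

\smallskip\noindent
\textbf{(i)$\Rightarrow$(ii):} This part is in the spirit of the deformation theorems in \cite{Cor,CEM}. Assume that (ii) fails, and let $B$ be any small open geodesic ball about $p$. We show that $B$ is not globally SCR.

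We first observe that \eqref{eq:Vstatic} has no nontrivial solution on $B$ with $V\geq0$ and $\kappa\geq0$. Indeed, such a solution must vanish at $p$, which is then a minimum of $V$. By \eqref{eq:divT}, $n\kappa=(n-1)\hat\Delta V(p)\leq0$, so $\kappa=0$. Along each geodesic from $p$, the function $V$ now solves a homogeneous linear second order equation with vanishing initial data. Hence $V\equiv0$.

Let $d$ be the distance to $\partial B$. Let $\phi$ be a smooth function which equals $e^{-1/d}$ in $B$ near $\partial B$ and vanishes outside $B$. Put $k_0=-\phi\hg$. Then
\[
D_{\hg}\scal(k_0)=-(n-1)\hat\Delta\phi+\scal^{\hg}\phi
\]
is asymptotic to $(n-1)d^{-4}e^{-1/d}$ at $\partial B$. Choose a positive smooth function $f_0$ on $B$ which equals $D_{\hg}\scal(k_0)$ near $\partial B$. Equip $\mathcal F=C_c^0(B)\oplus\R f_0$ with the norm $\sup|f|/f_0$, and consider the linear map
\[
C_c^\infty(S^2B)\oplus\R k_0\to\mathcal F\oplus\R,\qquad k\mapsto\Bigl(D_{\hg}\scal(k),\,-\int_B\tr k\Bigr).
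\]

We claim that its image meets the open convex cone $\{(f,t):\inf f/f_0>0,\ t>0\}$. Otherwise, the Hahn--Banach theorem gives a nonzero functional $(f,t)\mapsto\ell(f)+\kappa t$ which is nonnegative on the cone and vanishes on the image. Then $\kappa\geq0$, and the restriction of $\ell$ to $C_c^0(B)$ is a nonnegative measure $V$. This measure solves \eqref{eq:Vstatic} in the sense of distributions, and it is smooth by the traced equation. By the observation above, $V=0$ and $\kappa=0$. But then $\ell(f_0)=\ell(D_{\hg}\scal(k_0))=0$ as well, which is a contradiction.

So there is $k$ with $D_{\hg}\scal(k)\geq f_0$ and $\int_B\tr k<0$. The nonlinear terms in $\scal^{\hg+tk}$ are bounded by a constant times $t^2f_0$, since near $\partial B$ they are $O(t^2d^{-8}e^{-2/d})$. For small $t>0$, the metric $g_1=\hg+tk$ therefore satisfies
\[
\scal^{g_1}>\scal^{\hg}\ \text{ on }B,\qquad \vol(B,g_1)<\vol(B,\hg),\qquad g_1=\hg\ \text{ outside }B .
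\]

It remains to restore the volume. Choose a small ball $B'\subset B$ on which $\inf\scal^{g_1}>\sup\scal^{\hg}$. The Gromov--Lawson construction \cite{GL}, in the quantitative form given for instance in \cite{Swe}, attaches a thin capped cylinder inside $B'$. The loss of scalar curvature and the change of volume can be made arbitrarily small. Lengthening the cylinder increases the volume continuously and without bound. For a suitable length we obtain a metric $g$ with $\scal^g>\scal^{\hg}$ on $B$ and $\vol(B,g)=\vol(B,\hg)$, which equals $\hg$ outside $B$.

Applying this to a slightly smaller ball shows that $B$ is not globally SCR. Since $B$ was arbitrarily small, (i) fails.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:Einstein} and \ref{cor:caps}]
If $\lambda\leq0$, take $V=1$ and $\kappa=-\lambda$. If $\lambda>0$ and $(V,\kappa)$ is as in (ii), then $V+\kappa/\lambda$ is a positive static potential. By \eqref{eq:divT}, the static equation on an Einstein manifold is equivalent to $\hat\nabla^2V=-\frac{\lambda}{n-1}V\hg$. This proves Corollary \ref{cor:Einstein}. For Corollary \ref{cor:caps}, take $V=\cos d(p,\cdot)$ and $\kappa=0$.
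\end{proof}

\section{Positivity of quasi-local mass}\label{sec:BY}

Theorem \ref{thm:comparison} requires $H-\hat H\geq-\epsilon$, and it has a quadratic error term. We remove both defects by attaching a quasi-spherical collar, as in Bartnik \cite{Bar} and Shi--Tam \cite{ST}. For static backgrounds, the monotonicity formula \eqref{eq:monotone} below is due to Lu and Miao \cite{LM}.

\begin{proof}[Proof of Theorem \ref{thm:BY}]
Normalize $V(p)=1$, and rescale so that $B$ has radius $1$. We will first choose a large number $\rho=\rho(n,\Lambda)\geq3$, and then take the original radius of $B$ small. In polar coordinates, $\hg=dt^2+\gamma_t$ on $S^{n-1}\times[1,\rho]$, and $(\hg,V)$ is as close to $(g_{\mathrm{eucl}},1)$ as we wish. Let $\hat A$ and $\hat H$ be the second fundamental form and the mean curvature of the sphere $\Sigma_t$ of radius $t$. Put
\[
\sigma_2=\tfrac12\bigl(\hat H^2-|\hat A|^2\bigr),\qquad q=\scal^{\gamma_t}-\scal^{\hg}=2\sigma_2-2\ric^{\hg}(\partial_t,\partial_t).
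\]
With $\alpha=\frac34(n-2)$, we may assume that
\begin{equation}\label{eq:nearflat}
q/\hat H\geq\alpha/t,\qquad V\sigma_2+\hat H\,\partial_tV\geq\tfrac12t^{-2}.
\end{equation}

The metric $u^2dt^2+\gamma_t$ has scalar curvature $\scal^{\hg}$ if and only if
\begin{equation}\label{eq:QS}
\hat H\,\partial_tu=-u^2\Delta^{\gamma_t}u+\tfrac12q\,(u-u^3).
\end{equation}
In this metric, $\Sigma_t$ has mean curvature $\hat H/u$. We solve \eqref{eq:QS} with $u=\hat H/H$ at $t=1$. Put $w=u^{-2}-1$, so that $-1<w\leq\Lambda^2$ initially. By \eqref{eq:nearflat} and the maximum principle, the quantities
\begin{equation}\label{eq:decay}
t^\alpha\max_{\Sigma_t}w_+\quad\text{and}\quad t^\alpha\max_{\Sigma_t}w_-\qquad\text{are nonincreasing.}
\end{equation}
Hence $u$ stays between positive constants and exists on $[1,\rho]$. For $t\geq2$, these constants depend only on $n$ and $\Lambda$.

Let $N_t$ be the union of $N$ and the collar up to $\Sigma_t$, and let $B(t)$ be the $\hg$-ball bounded by $\Sigma_t$. The mean curvatures agree along $\Sigma_1$, so $N_t$ is a fill-in of the kind allowed in Section \ref{sec:comparison}. Define
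\[
m(t)=\int_{\Sigma_t}V\hat H\bigl(1-u^{-1}\bigr)+\kappa\bigl(\vol N_t-\vol B(t)\bigr).
\]
We have to show that $m(1)\geq0$. The Riccati equation and the normal component of \eqref{eq:Vstatic} read
\[
\partial_t\hat H+\hat H^2=2\sigma_2-\ric^{\hg}(\partial_t,\partial_t),\qquad
\Delta^{\gamma_t}V=\kappa+\hat H\,\partial_tV+V\ric^{\hg}(\partial_t,\partial_t).
\]
Using \eqref{eq:QS} and then these two identities, we compute
\begin{equation}\label{eq:monotone}
\begin{split}
m'(t)&=\int_{\Sigma_t}\Bigl[\bigl(\hat H\partial_tV+V\partial_t\hat H+V\hat H^2\bigr)(1-u^{-1})\\
&\qquad\qquad-(u-1)\Delta^{\gamma_t}V+\tfrac12Vq\,(u^{-1}-u)+\kappa(u-1)\Bigr]\\
&=-\int_{\Sigma_t}\bigl(V\sigma_2+\hat H\,\partial_tV\bigr)\frac{(u-1)^2}{u}.
\end{split}
\end{equation}
In particular, $\delta:=m(1)-m(\rho)$ is nonnegative.

On $2\leq t\leq3$, equation \eqref{eq:QS} is a homogeneous linear equation for $u-1$. It is uniformly parabolic with bounded coefficients. The local maximum estimate for such equations \cite[Chapter VII]{Lie} gives
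\[
\max_{\Sigma_3}w^2\leq C_\Lambda\int_2^3\!\int_{\Sigma_t}(u-1)^2\,dt\leq C_\Lambda\,\delta ,
\]
where $C_\Lambda$ denotes constants depending only on $n$ and $\Lambda$. By \eqref{eq:decay},
\[
\max_{\Sigma_\rho}|w|\leq\Lambda^2\rho^{-\alpha},\qquad \max_{\Sigma_\rho}w^2\leq C_\Lambda\rho^{-2\alpha}\delta .
\]

Now multiply lengths by $(2\rho)^{-1}$ and apply Theorem \ref{thm:comparison} to $N_\rho$, with $h=\hat H(u^{-1}-1)$. In this scale $|h|\leq C|w|$, which is at most $\epsilon$ for large $\rho$. Assumptions (A) and (B) hold by Remark \ref{rem:scaling}. Since $m$ scales like length to the power $n-2$, inequality \eqref{eq:comparison} gives
\[
m(\rho)\geq-C\rho^{n-2}\max_{\Sigma_\rho}w^2\geq-C_\Lambda\rho^{-(n-2)/2}\delta .
\]
Choose $\rho$ so large that the right hand side is at least $-\delta/2$. Then
\[
m(1)=m(\rho)+\delta\geq\delta/2\geq0 .
\]

If $m(1)=0$, then $\delta=0$, and \eqref{eq:monotone} gives $u\equiv1$. Thus $H=\hat H$ and $\kappa(\vol(N,g)-\vol(B,\hg))=0$. Theorem \ref{thm:comparison}, applied to $N$ with $h=0$, shows that $(N,g)$ is isometric to $(B,\hg)$.
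\end{proof}

\end{document}
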